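\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Atyp}{Atyp}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\bar{\mathbb Q}}
\newcommand{\CC}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathcal A_2}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cV}{\mathcal V}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}

\title{Uniform height bounds for atypical points on curves in $\mathcal A_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the heights of the $E^2$-, $E\times\mathrm{CM}$- and QM-points of a Hodge-generic curve $Z\subset\A$ uniformly in $Z$. Let $H$ be the height of $Z$ plus the height of one such point; the second term can be dropped if $Z$ is not complete. Our bound has absolute constants, is polynomial in the degrees, and is linear in $H$ up to logarithms. It needs no hypothesis on reduction. We deduce a quantitative Zilber--Pink theorem: a curve of bounded degree over a number field of bounded degree has $O(H^{\epsilon})$ such points, each of height $O(H^{1+\epsilon})$. The exponent $1$ is optimal. The proof uses the algebraic functions that parametrize torsion points in place of period $G$-functions.
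\end{abstract}

\maketitle

\section{Introduction}

Let $Z\subset\A$ be an irreducible closed curve over $\Qb$ which is Hodge generic, meaning that it lies in no proper special subvariety. Write $\Atyp(Z)$ for the set of its non-special points that lie on a special curve. The abelian surface at such a point is isogenous to the square of a non-CM elliptic curve (type $E^2$), or is isogenous to the product of a CM and a non-CM elliptic curve (type $E\times\mathrm{CM}$), or is simple with quaternionic multiplication (type QM). The Zilber--Pink conjecture asks that $\Atyp(Z)$ be finite.

In the approach of Pila and Zannier \cite{PZ}, the difficult input is a bound for the height of these points in terms of their degree. Daw and Orr \cite{DO1,DO2,DO3} obtained it from Andr\'e's $G$-functions \cite{An89} for curves with multiplicative degeneration. Papas centered the $G$-functions at an $E^2$- or $E\times\mathrm{CM}$-point $s_0$ with everywhere potentially good reduction. He proved \cite[Theorem~1.3]{Pa1} that every point $s$ of these two types satisfies
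\begin{equation}\label{eq:papas}
h(s)\le c_1\bigl([K(s):\Q]\,(1+|\Sigma_{K,\mathrm{ssing}}(s,0)|)\bigr)^{c_2}.
\end{equation}
Here $\Sigma_{K,\mathrm{ssing}}(s,0)$ is the set of supersingular places at which $s$ is close to $s_0$, and $c_1,c_2$ depend on the curve and on $s_0$. The QM case is treated in \cite{Pa2}.

In 2026, preprints of OpenAI \cite{OAI} established the finiteness of $\Atyp(Z)$ for every $Z$. Papas \cite{Pa3} then proved the conjecture for curves in $Y(1)^3$, through a bound like \eqref{eq:papas} with no supersingular term, whose constants again depend on the curve and on the center. For a fixed $Z$, finiteness supersedes \eqref{eq:papas}. It does not say how large or how numerous the atypical points can be as $Z$ varies. That is the question addressed here.

\subsection{Height bounds}
Fix a projective embedding over $\Q$ of the Baily--Borel compactification of $\A$. It defines the Weil height $h$, the degree of $Z$, and the height $h(Z)$ of the Chow form of the closure of $Z$.

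\begin{theorem}\label{thm:height}
There are absolute constants $c,\kappa>0$ with the following property. Let $Z\subset\A$ be a Hodge-generic curve of degree $\delta$ defined over a number field $K$, and let $s\in\Atyp(Z)$.
\begin{enumerate}
\item For every $s_0\in\Atyp(Z)$, with $H=3+h(Z)+h(s_0)$, we have
\[
h(s)\le c\,\bigl(\delta\,[K(s,s_0):\Q]\log H\bigr)^{\kappa}H .
\]
\item If $Z$ is not complete, then with $H=3+h(Z)$ we have
\[
h(s)\le c\,\bigl(\delta\,[K(s):\Q]\log H\bigr)^{\kappa}H .
\]
\end{enumerate}
\end{theorem}

Thus in \eqref{eq:papas} the supersingular term and the reduction hypothesis disappear, the exponent becomes absolute, and the dependence of $c_1$ on the curve and the center is controlled. In (2), any degeneration is allowed.

\subsection{Applications to Zilber--Pink}
Suppose $\Atyp(Z)\neq\emptyset$. Put $H_Z=3+h(Z)$ if $Z$ is not complete, and $H_Z=3+h(Z)+\min_{s_0\in\Atyp(Z)}h(s_0)$ otherwise. Point counting removes the degree of $s$ from the bound.

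\begin{theorem}\label{thm:zp}
For all $\delta\ge1$ and $\epsilon>0$ there is a constant $c(\delta,\epsilon)$ such that every Hodge-generic curve $Z\subset\A$ of degree at most $\delta$, defined over a number field of degree $k$, satisfies
\[
|\Atyp(Z)|\le c(\delta,\epsilon)\,(kH_Z)^{\epsilon},\qquad
\max_{s\in\Atyp(Z)}h(s)\le c(\delta,\epsilon)\,k^{2\kappa}H_Z^{1+\epsilon}.
\]
\end{theorem}

This is a quantitative form of the finiteness theorem of \cite{OAI}, which we do not use. The exponent of $H_Z$ in the height bound cannot be taken below $1$; see Remark~\ref{rem:sharp}.

\subsection{The method}
At a place $v$ where $s$ is close to $s_0$, the power series parametrizing the $\ell$-torsion converge and give an isomorphism $\tau_v$ between the $\ell$-torsion groups of the two fibers. If $h(s)$ is large, the $\tau_v$ are equidistributed among all symplectic isomorphisms. This is a form of Weil's decomposition theorem, and we prove it with auxiliary polynomials in the tradition of Runge, Sprind\v{z}uk \cite{Sp}, Bombieri \cite{Bo} and D\`ebes \cite{De}. Only algebraic functions occur. This keeps all estimates polynomial in the degree of $Z$, and no $p$-adic comparison theorem is needed.

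To contradict equidistribution, we sort the places by their Frobenius elements and compare $s$ with a Galois conjugate. This idea is not ours. It appears in \cite[\S1.2]{Pa3}, which builds on \cite{OAI}, as does the endgame in which an isogeny forces Frobenius to act on the endomorphisms by signs. We exclude the signs by prescribing $\tau_v$ modulo an auxiliary prime.

\subsection{Further directions}
One would like $H_Z=3+h(Z)$ for complete curves as well. We do not prove this. For such curves Theorem~\ref{thm:zp} bounds all atypical points in terms of the lowest one, and leaves that one unbounded.

\subsection{Notation}
A \emph{place} is a place $v$ of $\Qb$, with completion $\CC_v$. The places above a place $w$ of a number field $L$ are given measure $[L_w:\Q_w]/[L:\Q]$. For a tuple $\xi$ put $|\xi|_v=\max_j|\xi_j|_v$ and $h(\xi)=\int\log^+|\xi|_v\,dv$. The height of a polynomial is that of its tuple of coefficients. For $\xi\ne0$, the \emph{weight} of a set $\cV$ of places is
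\[
\wt_\xi(\cV)=\int_{\cV}\log^+\frac1{|\xi|_v}\,dv .
\]
If $\xi$ is a single number, the set of all places has weight $h(\xi)$. Constants implied by $O(\cdot)$ and $\ll$ are absolute unless indicated: they depend only on models fixed once and for all. We fix an embedding $\Qb\subset\CC$.

\section{Endomorphisms and monodromy}

\subsection{Sizes}
Fix $H\ge1$, and let $D\ge2$. A polynomial over $\Qb$ has \emph{size} at most $D$ if its degree is at most $D$ and its height is at most $DH$. A closed subvariety of a fixed quasi-projective variety has size at most $D$ if it is cut out by such polynomials. A Laurent series $y(u)$ has size at most $D$ if $f(u,y(u))=0$ for some nonzero $f$ of size at most $D$.

We use the following consequences of the arithmetic B\'ezout theorem and elimination theory without further comment; see \cite{BGS,KPS}. In a fixed ambient space, start from objects of size at most $D$. Then their intersections, irreducible components, singular loci and closures of projections have size $D^{O(1)}$, as do factors and resultants of polynomials. Isolated points have height at most $D^{O(1)}H$. We also need the quantitative Eisenstein theorem \cite{BB}.

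\begin{lemma}\label{lem:eis}
Let $y=cu^j(1+\sum_{i\ge1}a_iu^i)$, $c\neq0$, have size at most $D$. Then $|j|\le D$ and $h(c)\le D^{O(1)}H$. Moreover $|a_i|_v\le A_v^i$ for all $i$ and $v$, where $A_v\ge1$ and $\int\log A_v\,dv\le D^{O(1)}H$.
\end{lemma}

In particular, for any $\xi\ne0$, the series converges at $\xi$ outside a set of places of weight at most $D^{O(1)}H$.

\subsection{Endomorphisms}
Let $(W,\omega)$ be a symplectic module of rank $4$ over a ring in which $2$ is invertible, with adjoint involution $\dagger$. Then $\End(W)$ is the direct sum of the scalars, the module $V$ of self-adjoint elements of trace zero, and the Lie algebra $\fg$ of anti-self-adjoint elements. The module $V$ has rank $5$ and carries the unimodular form $\langle a,b\rangle=\tr(ab)/4$, with $ab+ba=2\langle a,b\rangle$. We write $Q(a)=\langle a,a\rangle$. Conjugation maps the symplectic similitudes to $\mathrm{SO}(V)$, with kernel the scalars.

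Now let the ring be $\F_\ell$ with $\ell$ odd. For $a,b\in\End(W)$ put
\[
\Phi_{a,b}(g)=\tr(g^{-1}agb),\qquad g\in\Sp(W).
\]
This is a quadratic polynomial in $g$, since $g^{-1}=g^\dagger$. The representations $V$ and $\fg$ are absolutely irreducible and nontrivial. Therefore
\begin{equation}\label{eq:coeff}
\text{$a\otimes b\mapsto\Phi_{a,b}$ sends nonzero elements of $V\otimes V$ or $\fg\otimes\fg$ to nonconstant functions}
\end{equation}
on the algebraic group $\Sp_4$.

For $k\in\{1,2\}$, call a subset of $\Sp_4(\F_\ell)^k$ \emph{thin} if it lies in the zero set of a polynomial of degree at most $4$ that is not identically zero on the algebraic group $\Sp_4^k$. By the Lang--Weil estimate, a thin set has density $O(1/\ell)$. We use the same word in torsors under this group, and the notation $\Phi_{a,b}(\tau)$ for isomorphisms $\tau$ between two symplectic spaces.

Let $X$ be the moduli scheme over $\Q$ of principally polarized abelian surfaces with full level $3$ structure. Fix finitely many affine open subsets $U\subset X$ over $\Q$ such that any two points lie in a common $U$. Embed each $U$ as a closed subvariety of an affine space, and embed the universal surface over $U$ in a projective space over $U$.

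For $P\in X(\Qb)$ let $A_P$ be the fiber and $R_P=\End(A_P)$, with the Rosati norm $\|a\|^2=\tr(aa^\dagger)$. Let $V_P,\fg_P\subset R_P$ be the saturated sublattices defined as above. Their ranks are $(2,1)$ in types $E^2$ and QM, which we call \emph{quaternionic}, and $(1,1)$ in type $E\times\mathrm{CM}$. For every prime $\ell$, the ring $R_P/\ell$ injects into $\End(A_P[\ell])$.

\begin{lemma}\label{lem:mw}
Let $P\in X(L)$ for a number field $L$. All elements of $R_P$ are defined over $L$. The discriminant of $R_P$ for the Rosati form, and the norms of suitable bases of $V_P$ and $\fg_P$, are at most $([L:\Q](2+h(P)))^{O(1)}$.
\end{lemma}

\begin{proof}
The first assertion is due to Silverberg \cite{Si}. The discriminant is polynomially bounded in $[L:\Q]$ and the Faltings height \cite{MW,GR}, and the latter is $O(1+h(P))$ \cite{Paz}. The form is integral and positive definite, so Minkowski's theorem gives a short basis of $R_P$. Four times its projections span sublattices of finite index in $V_P$ and $\fg_P$, which gives the last assertion.
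\end{proof}

\subsection{Arcs and monodromy}
An \emph{arc} is a point $\gamma\in U^k(\Qb((u)))$, $k\in\{1,2\}$, whose coordinates are algebraic over $\Qb(u)$. Its size is that of its coordinates. It is \emph{regular} if they are power series. We always assume that each of its $k$ components has Zariski dense image in a Hodge-generic curve of $\A$.

Let $C_\gamma\subset\mathbb A^1\times U^k$ be the curve with generic point $(u,\gamma)$, and $F_\gamma\subset\Qb((u))$ its function field. Let $A_\gamma$ be the product of the $k$ abelian surfaces over $F_\gamma$. Let $G_n(\gamma)$ be the Galois group of $F_\gamma(A_\gamma[n])/F_\gamma$. It is the reduction modulo $n$ of the monodromy group of the smooth locus of $C_\gamma$.

For a Hodge-generic curve $Z\subset\A$, let $\widetilde Z$ be an irreducible component of its preimage in the Siegel space $\mathbb H_2$, and let $\Gamma_Z$ be the stabilizer of $\widetilde Z$ in $\Sp_4(\Z)$. By Andr\'e's normality theorem \cite{An92}, $\Gamma_Z$ is Zariski dense in $\Sp_4$. Call a prime $\ell$ \emph{good for $Z$} if $\Gamma_Z$ surjects onto $\Sp_4(\F_\ell)$. This holds whenever $G_\ell(\gamma)=\Sp_4(\F_\ell)$ for some arc over $Z$.

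\begin{lemma}\label{lem:mono}
Let $\gamma$ be an arc of size at most $D$. At least one of the following holds.
\begin{enumerate}
\item $G_\ell(\gamma)=\Sp_4(\F_\ell)^k$ for all but $D^{O(1)}$ primes $\ell$.
\item $k=2$, and there is an isogeny $\phi$ over $F_\gamma$ from the first factor of $A_\gamma$ to the second, with $\phi^\dagger\phi=m$ for an integer $m\le\exp(D^{O(1)})$. No prime that is good for both image curves $Z_1,Z_2\subset\A$ divides $m$.
\end{enumerate}
Moreover, if the local monodromy at $u=0$ is $1+N$ with $N\ne0$ and $N^2=0$, then $N\equiv0\pmod\ell$ for only $D^{O(1)}$ primes $\ell$.
\end{lemma}

\begin{proof}
\emph{Generators.} Cover $U(\CC)^k$ once and for all by finitely many contractible open semialgebraic sets $O_i$, and choose symplectic bases of homology over each. Only finitely many transition matrices occur. Let $S$ be either the smooth locus of $C_\gamma(\CC)$, or the component of $C_\gamma(\CC)\cap\{0<|u|<r\}$ parametrized by $\gamma$, for small $r$. By the Thom--Milnor bound, the preimages of the $O_i$ in $S$ have $D^{O(1)}$ components. Using a spanning tree in the nerve of this cover, we see that the monodromy group of $S$ is generated by products of $D^{O(1)}$ transition matrices. Their entries are at most $B=\exp(D^{O(1)})$. The second choice of $S$ proves the last assertion. Let $\Gamma\subset\Sp_4(\Z)^k$ be the group obtained from the first. Each projection of $\Gamma$ is Zariski dense.

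\emph{The case where $\Gamma$ is Zariski dense.} Let $\mathcal P$ be the lattice of functions on $\Sp_4^k$ given by integer polynomials of degree at most a large absolute constant $e$, and let $r$ be its rank. Evaluation at the words of length at most $j$ in the generators spans a subspace of $\mathcal P^\vee\otimes\Q$. These subspaces increase with $j$ and are stationary once two consecutive ones agree. By density, some $r$ words of length at most $r$ therefore have nonzero evaluation determinant. This determinant is at most $B^{O(1)}$. If $\ell$ does not divide it, a polynomial of degree at most $e$ over $\bar\F_\ell$ that vanishes on $G_\ell(\gamma)$ vanishes on $\Sp_4^k$.

Take such an $\ell$, larger than an absolute constant, and let $G$ be a projection of $G_\ell(\gamma)$ to one factor. If $\ell\nmid|G|$, Jordan's theorem gives an identity $a^Jb^J=b^Ja^J$ on $G$ with $J$ absolute. Applying the above in each variable extends it to $\Sp_4$, which is absurd. So $G$ contains elements of order $\ell$. Let $\mathbf G$ be the algebraic group generated by the one-parameter subgroups through them. Its Lie algebra is nonzero and stable under $G$, hence under $\Sp_4$. So $\mathbf G=\Sp_4$. By Nori's theorem \cite[Theorem~B]{No}, $G$ contains the subgroup of $\mathbf G(\F_\ell)$ generated by elements of order $\ell$, whence $G=\Sp_4(\F_\ell)$.

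For $k=2$, Goursat's lemma shows that a proper subgroup of $\Sp_4(\F_\ell)^2$ with full projections maps onto the graph of an automorphism of $\mathrm{PSp}_4(\F_\ell)$. Such an automorphism is conjugation by a similitude. So $\tr(g_1)^2-\tr(g_2)^2$ would vanish on $G_\ell(\gamma)$, which is impossible. This gives (1).

\emph{The case where $\Gamma$ is not Zariski dense.} Then $k=2$. Goursat's lemma for the Zariski closure gives $\tr g_1=\pm\tr g_2$ on $\Gamma$. Both traces are $1$ modulo $3$, so they are equal, and the two local systems are isomorphic over $\Q$. Their group of homomorphisms has rank one. By the theorem of the fixed part it has Hodge type $(0,0)$, so a generator is an isogeny $\phi$ of abelian schemes \cite[\S4]{Del}. It is defined over $\Qb$ by rigidity. Schur's lemma gives $\phi^\dagger\phi=m$, and Cramer's rule gives $m\le B^{O(1)}$.

We may choose the components so that $\widetilde Z_2=\phi\widetilde Z_1$. The stabilizer $\Lambda$ of $\widetilde Z_1$ in $\Sp_4(\mathbb R)$ contains $\Gamma_{Z_1}$ and $\phi^{-1}\Gamma_{Z_2}\phi$. It is a proper closed subgroup whose Lie algebra is normalized by a Zariski dense group, so it is discrete. It acts properly by hyperbolic isometries on the normalization of $\widetilde Z_1$, whose quotient by $\Gamma_{Z_1}$ has finite area. Hence $\Gamma_{Z_1}$ has finite index in $\Lambda$, and $\Lambda\cap\Sp_4(\Q)$ preserves a lattice. If $\ell$ is good for both curves, the $\ell$-adic completion of this lattice is a multiple both of $\Z_\ell^4$ and of $\phi^{-1}\Z_\ell^4$. As $\phi$ is primitive, $\ell\nmid m$.
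\end{proof}

\section{Algebraic functions centered at a fiber}

\subsection{The auxiliary polynomial}
Let $f\in\Qb[u,y]$ be irreducible, of degree $M\ge1$ in $y$. Its roots are the series $y(\zeta u^{1/e})$, $\zeta^e=1$, where $(e,y)$ runs through a finite set of pairs with $\sum e=M$. We call these pairs the \emph{branches} of $f$.

Let $r\in\{1,2\}$. For $1\le j\le r$ let $f_j$ be irreducible, of size at most $D$, and monic of degree $M_j$ in $y$. Let $f_j(\xi_j,\eta_j)=0$ with $\xi_j\ne0$, and put $\xi=(\xi_j)$. If $r=1$, let $\Omega$ be a set of branches of $f_1$ and put $\mu=\sum_\Omega e/M_1$. If $r=2$, let $\Omega$ be a set of pairs of branches of $f_1,f_2$, all with $e=1$, and put $\mu=|\Omega|/M_1M_2$. Let $\cV$ be the set of places at which, for some member of $\Omega$, each series $y_j$ converges to $\eta_j$ at an $e$-th root of $\xi_j$.

\begin{lemma}\label{lem:aux}
Let $0<\epsilon<1$. Then
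\[
\wt_\xi(\cV)\le(\mu^{1/r}+\epsilon)\,h(\xi)+(D/\epsilon)^{O(1)}H,
\]
unless $r=2$ and $\xi$ is a zero of a nonzero polynomial of size $(D/\epsilon)^{O(1)}$.
\end{lemma}

\begin{proof}
Put $T=\lceil(2+2D^2)/\epsilon\rceil$ and $T_0=\lceil\mu^{1/r}(T+1)\rceil$. We seek a nonzero polynomial $P$, of total degree at most $T_0$ in $u_1,\dots,u_r$ and of degree less than $M_j$ in $y_j$, such that $P(u^e,y(u))$ vanishes to order at least $eT$ for each member of $\Omega$. With $M=\prod M_j$, there are $M\binom{T_0+r}{r}$ unknowns and only $\mu M\binom{T+r-1}{r}$ linear conditions. So $P$ exists. By Lemma~\ref{lem:eis} and Cramer's rule we can take it of size $(DT)^{O(1)}$.

The ring $\Qb[u_j,y_j]_{j\le r}/(f_1,\dots,f_r)$ is a domain, free over $\Qb[u_1,\dots,u_r]$, and $P$ is nonzero in it. Its norm is a nonzero polynomial of size $(DT)^{O(1)}$, which vanishes at $\xi$ if $P(\xi,\eta)=0$. For $r=2$ this is the stated exception. For $r=1$ it gives $h(\xi)\le(DT)^{O(1)}H$, and the inequality follows. So assume $P(\xi,\eta)\ne0$.

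Let $c_v=2$ at infinite places and $c_v=1$ at finite places. By Lemma~\ref{lem:eis} there are $A_v,B_v\ge1$, with $\int\log(A_vB_v)\,dv\le(DT)^{O(1)}H$, such that the coefficients in degree $i$ of each $P(u^e,y(u))$ are bounded by $B_v(c_vA_v)^i$. The places with $|\xi|_v\ge(c_v^2A_v)^{-D}$ have weight at most $(DT)^{O(1)}H$. At the other places of $\cV$, summing the tail gives
\[
|P(\xi,\eta)|_v\le B_v'\,|\xi|_v^T ,
\]
where $B'_v\geq1$ satisfies a bound of the same form as $B_v$. Since the $f_j$ are monic, we may also arrange that $|P(\xi,\eta)|_v\le B'_v\max(1,|\xi|_v)^{T_0+2D^2}$ at every place. The product formula yields
\[
T\wt_\xi(\cV)\le(T_0+2D^2)\,h(\xi)+(DT)^{O(1)}H .
\]
Finally $T_0+2D^2\le(\mu^{1/r}+\epsilon)T$.
\end{proof}

\subsection{$v$-adic proximity}
Let $\gamma$ be an arc and $(\xi,z)\in C_\gamma(\Qb)$, with $\xi\ne0$. Let $n\geq1$ be such that all points of $A_\gamma[n]$ are defined over $\Qb((u))$. If $\gamma$ is regular this holds for every $n$, and setting $u=0$ identifies $A_\gamma[n]$ with $A_{\gamma(0)}[n]$.

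For finite $v$, let $\cR_v\subset\CC_v((u))$ be the ring of series converging for $0<|u|\le|\xi|_v$. For infinite $v$, let it be the ring of series with radius of convergence greater than $2|\xi|_v$. It is a principal ideal domain. We call $v$ \emph{$n$-close} if $|\xi|_v<1$, the arc and all points of $A_\gamma[n]$ are defined over $\cR_v$, and $\gamma(\xi)=z$. Evaluation at $\xi$ then gives an isomorphism
\[
\tau_v:A_\gamma[n]\longrightarrow A_z[n].
\]
If $(\xi,z)$ is a smooth point of $C_\gamma$, the specialization isomorphisms $A_\gamma[n]\to A_z[n]$ at this point form a torsor $\cT_n$ under $G_n(\gamma)$. They respect the Weil pairings, and $\tau_v\in\cT_n$.

\begin{prop}\label{prop:equi}
There is an absolute constant $\kappa_0$ such that the following holds. Let $\gamma$ have size at most $D$, let $n\le D$, and suppose $h(\xi)\ge D^{\kappa_0}H$. Then $(\xi,z)$ is a smooth point of $C_\gamma$. The $1$-close places that are not $n$-close have weight at most $D^{O(1)}H$. For every $\tau\in\cT_n$,
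\[
\frac{h(\xi)}{2M}\le\wt_\xi\{v\text{ $n$-close}:\tau_v=\tau\}\le\frac{2h(\xi)}{M},
\]
where $M=|G_n(\gamma)|\,[F_\gamma:\Qb(u)]\le D^{O(1)}$.
\end{prop}

\begin{proof}
Singular points have height at most $D^{O(1)}H$, which gives the first claim.

Fix a complete system of addition laws on the universal surface. Composing them along an addition chain of length $O(\log n)$ shows that its $n$-torsion subscheme is cut out by equations of degree and height $(2n)^{O(1)}$. Choose a hyperplane at infinity, with integer coefficients bounded by $D^{O(1)}$, that misses the $n$-torsion over $z$. Choose a basis $(P_i)$ of the $n$-torsion of each factor of $A_\gamma$. The affine coordinates of $(u,\gamma,(P_i))$ are series of size $D^{O(1)}$. They parametrize an irreducible curve $C_n$ of degree $M$ over the $u$-line. By Lemma~\ref{lem:eis} they lie in $\cR_v$ outside a set of weight $D^{O(1)}H$. This gives the second claim.

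Choose a linear form $\lambda$ in these coordinates, with integer coefficients bounded by $D^{O(1)}$, that generates the function field of $C_n$ over $\Qb(u)$ and separates the points of $C_n$ above $\xi$. Let $f_0(u)$ be the leading coefficient of its irreducible equation. Then $f_0(\xi)\ne0$, because $h(\xi)$ is large. The series $y=f_0\lambda$ is a branch, with $e=1$, of a monic irreducible polynomial $f$ of degree $M$ and size $D^{O(1)}$.

Let $\eta$ be the value of $f_0\lambda$ at the point $(\xi,z,(\tau P_i))\in C_n$. Outside a set of weight $D^{O(1)}H$, the equality $y(\xi)=\eta$ holds in $\CC_v$ exactly when $v$ is $n$-close and $\tau_v=\tau$. Lemma~\ref{lem:aux}, with $\epsilon=1/(4M)$ and $\Omega$ consisting of this branch, gives the upper bound.

Outside another set of weight $D^{O(1)}H$, all branches of $f$ converge, so one of them takes the value $\eta$. By Lemma~\ref{lem:aux}, the branches other than $y$ account for weight at most $(1-3/(4M))h(\xi)+D^{O(1)}H$. The total weight is $h(\xi)$, so the lower bound follows.
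\end{proof}

In particular, if $n=\ell$ is prime and $G_\ell(\gamma)=\Sp_4(\F_\ell)^k$, then
\begin{equation}\label{eq:thin}
\wt_\xi\{v\text{ $\ell$-close}:\tau_v\in\Theta\}\ll h(\xi)/\ell\qquad\text{for every thin }\Theta\subset\cT_\ell .
\end{equation}

\begin{prop}\label{prop:two}
For $j=1,2$ let $\gamma_j$ be an arc in $U$, with a point $(\xi_j,z_j)$, satisfying the hypotheses of Proposition~\ref{prop:equi} for a prime $n=\ell$. Suppose $G_\ell(\gamma_j)=\Sp_4(\F_\ell)$. Let $\cV$ be a set of places, $\ell$-close for both arcs, at which $(\tau_{1,v},\tau_{2,v})$ lies in a fixed thin set. Put $\xi=(\xi_1,\xi_2)$. Then either
\[
\wt_\xi(\cV)\ll\ell^{-1/2}h(\xi)+D^{O(1)}H,
\]
or $\xi$ is a zero of a nonzero polynomial of size $D^{O(1)}$.
\end{prop}

\begin{proof}
For each $j$ fix $\tau_j$ in the torsor, and construct $f_j,y_j,\eta_j$ as in the last proof. The conjugates $g(y_j)$, for $g\in G_\ell(\gamma_j)$, are distinct branches of $f_j$ with $e=1$. Outside a set of weight $D^{O(1)}H$, the equality $\tau_{j,v}\,g=\tau_j$ implies $g(y_j)(\xi_j)=\eta_j$. So Lemma~\ref{lem:aux} applies with $r=2$, $\mu\ll1/\ell$ and $\epsilon=1/\ell$.
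\end{proof}

\begin{lemma}\label{lem:prol}
Let $\ell$ be prime and let $v\nmid\ell$ be a finite $\ell$-close place. Then all $\ell$-power torsion points of $A_\gamma$ are defined over $\cR_v[u^{1/\ell^\infty}]$. If $\gamma$ is regular, $v$ is $\ell^j$-close for every $j$.
\end{lemma}

\begin{proof}
The fundamental group of $\operatorname{Spec}\cR_v$ acts trivially on $A_\gamma[\ell]$, so it acts on the Tate module through a pro-$\ell$ group. The ring $\cR_v$ is principal. Its units are $cu^j(1+x)$ with $x$ of Gauss norm less than $1$, so modulo $\ell$-th powers they are generated by $u$. By Kummer theory, the maximal pro-$\ell$ quotient of the fundamental group is procyclic, and it corresponds to $\cR_v[u^{1/\ell^\infty}]$. If $\gamma$ is regular, the torsion points involve no fractional powers of $u$.
\end{proof}

\section{Relative positions of endomorphisms}

\subsection{Two atypical fibers}
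Let $s,t\in X(\Qb)$ be points of the three types under consideration. Let $q$ be an odd prime dividing neither of the discriminants of $R_s$ and $R_t$. If both points have type $E\times\mathrm{CM}$, assume that $q$ splits in both CM fields.

\begin{prop}\label{prop:pos}
There is a symplectic isomorphism $\bar\tau:A_t[q]\to A_s[q]$ with the following property. Identify $T_qA_t$ with $T_qA_s$ by any symplectic lift of $\bar\tau$. Let $\pi$ be an automorphism of this lattice which is a symplectic similitude. Suppose that conjugation by $\pi$ acts on both $V_s$ and $V_t$ by a sign $\epsilon_1$, and on both $\fg_s$ and $\fg_t$ by a sign $\epsilon_2$. Then $\pi$ is a scalar.
\end{prop}

\begin{proof}
We must show that $\pi$ acts trivially on $V$. We use two facts.

(a) Over $\F_q$, an isometry between nondegenerate subspaces of $V$ of dimension at most $3$ is induced by $\Sp_4(\F_q)$. Indeed, it extends to $V$ by Witt's theorem. Its determinant and spinor norm can be corrected on the orthogonal complement, which has dimension at least $2$.

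(b) Let $\Lambda$ be a unimodular quadratic $\Z_q$-lattice of odd rank. Let $\Lambda'$ be a direct summand of corank one reducing to $e^\perp$, where $e$ is a nonzero isotropic vector modulo $q$. If $\pi\in\mathrm{SO}(\Lambda)$ acts on $\Lambda'$ by a sign $\epsilon$, then $\pi=1$. Indeed, write $\Lambda'=x^\perp$ with $x$ primitive, so that $q\mid Q(x)$. The isometry $\epsilon\pi$ fixes a hyperplane. So it is the identity, or $Q(x)\neq0$ and it is the reflection in $x$. This reflection does not preserve $\Lambda$. Hence $\pi=\epsilon$, and $\epsilon=\det\pi=1$.

Next we describe the two types over $\Z_q$. If $P$ is quaternionic, $V_P$ is a unimodular plane, and $\fg_P$ is spanned by the product of the two vectors of an orthogonal basis. This forces $\epsilon_2=1$.

If $P$ has type $E\times\mathrm{CM}$, let $\varepsilon_P$ be the projector onto the CM factor. Then $V_P$ is spanned by $\beta_P=1-2\varepsilon_P$, with $Q(\beta_P)=1$. The line $\fg_P$ is spanned by an element $\iota$ with $\iota^2=\nu\varepsilon_P$, where $\nu$ is a unit. Thus $\pi$ commutes with $\varepsilon_P$, which forces $\epsilon_1=1$. The operator $J_P=[\iota,\cdot\,]$ on $V$ is skew-adjoint and kills $\beta_P$. Elements of $\beta_P^\perp$ anticommute with $\beta_P$, and it follows that $J_P^2=\nu$ on $\beta_P^\perp$. So for $x\in\beta_P^\perp$ we have $J_Px\perp x$ and $Q(J_Px)=-\nu Q(x)$. Also $\pi J_P=\epsilon_2J_P\pi$ on $V$.

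We now choose $\bar\tau$ using (a). All choices of vectors are made modulo $q$.

\emph{Case 1: both points are quaternionic.} The ternary space $V_t^\perp$ contains a hyperbolic plane. Let $e$ be a nonzero isotropic vector in that plane, and let $Y\supset V_t$ be the orthogonal complement of the plane. The nondegenerate ternary space $Y$ contains a plane $Y'\ne V_t$ isometric to $V_s$. Let $\lambda$ be a linear form on $Y'$ that is nonzero on the line $Y'\cap V_t$. Place $V_s$ at $\{x+\lambda(x)e:x\in Y'\}$. Then $V_s+V_t=e^\perp$ modulo $q$, and (b) applies.

\emph{Case 2: one point of each kind.} Here $\epsilon_1=\epsilon_2=1$. By symmetry let $s$ be quaternionic, with $V_s$ having an orthogonal basis of norms $c_1,c_2$. Choose $x_1\perp\beta_t$ with $Q(x_1)=c_1$. Choose $x_2$ orthogonal to $\beta_t,x_1,J_tx_1$ with $Q(x_2)=c_2$. Place $V_s$ at $\langle x_1,x_2\rangle$. Then $\beta_t$, $V_s$ and $J_tV_s$ span $V$, and $\pi$ fixes them pointwise.

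\emph{Case 3: both points have type $E\times\mathrm{CM}$.} As $q$ splits, we may scale so that $\nu=1$ for both. Choose $x_P\perp\beta_P$ with $Q(x_P)=1$. The orthogonal triple $(\beta_P,x_P,J_Px_P)$ has norms $(1,1,-1)$. Its complement has an orthogonal basis $x,J_Px$ with opposite norms, so it is a hyperbolic plane. For $P=t$, let $e$ be a nonzero isotropic vector in this plane. Place
\[
(\beta_s,\ x_s,\ J_sx_s)\quad\text{at}\quad(x_t,\ \beta_t,\ J_tx_t+e).
\]
Over $\Z_q$, the element $\pi$ fixes $\beta_s$ and $\beta_t$, so it acts with determinant one on the unimodular ternary lattice $\Lambda=\langle\beta_s,\beta_t\rangle^\perp$. It acts by $\epsilon_2$ on the vectors $J_t\beta_s,J_s\beta_t\in\Lambda$. Modulo $q$ these span $\langle J_tx_t,e\rangle$, which is the orthogonal of $e$ in $\Lambda/q$. Again (b) applies.
\end{proof}

\subsection{A degenerate fiber}

\begin{lemma}\label{lem:deg}
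Let $\ell$ exceed an absolute constant. Let $b,N\in\fg(\F_\ell)$ be nonzero, with $b$ semisimple and $N^2=0$. Then $\Phi_{b,N}$ takes both the value zero and a nonzero value on $\Sp_4(\F_\ell)$.
\end{lemma}

\begin{proof}
The zero set is thin by \eqref{eq:coeff}, so a nonzero value occurs. Write $Nx=\sum_{i\le r}c_i\,\omega(x_i,x)x_i$, where $c_i\ne0$ and the $x_i$ form a basis of the isotropic space $\operatorname{im}N$. Then $\Phi_{b,N}(g)=\sum c_iB(gx_i)$, where $B(x)=\omega(x,bx)$. If $r=1$, send $x_1$ to a nontrivial zero of $B$.

Let $r=2$. In suitable symplectic coordinates over $\bar\F_\ell$ we have $B=b_1p_1q_1+b_2p_2q_2$. On the Lagrangians $(q_1,q_2)=(p_1,p_2)$ and $(q_1,q_2)=(p_2,p_1)$, it restricts to $b_1p_1^2+b_2p_2^2$ and $(b_1+b_2)p_1p_2$. One of these is nondegenerate. Hence the $g$ for which $B$ is degenerate on $g(\operatorname{im}N)$ form a thin set, and $B$ is nondegenerate on some Lagrangian over $\F_\ell$. There $B$ takes each nonzero value at least $\ell-1$ times. So this Lagrangian has a basis $y_1,y_2$ with $B(y_1)=c_2$ and $B(y_2)=-c_1$. Take $g$ with $gx_i=y_i$.
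\end{proof}

\section{Height bounds and applications}

Let $d$ be the field degree appearing in the relevant part of Theorem~\ref{thm:height}, and put
\[
D=2+\delta+d+\log(H+h(s)).
\]
It suffices to prove $h(s)\le D^{O(1)}H$. Indeed, this implies $\log(H+h(s))\ll\log(\delta dH)$, and substituting back gives the theorem.

We therefore assume $h(s)>D^{\kappa_1}H$, for a large absolute constant $\kappa_1$, and derive a contradiction. All exponents $O(1)$ below are independent of $\kappa_1$. A positive number is \emph{small} if it is at most $D^{O(1)}$. There is always a small prime that exceeds a given small number and avoids a given set of $D^{O(1)}$ primes. By Lemma~\ref{lem:mw}, the discriminants and basis norms at the points considered have small logarithm.

\subsection{Proof of Theorem~\ref{thm:height}(1)}
Write $t=s_0$. Lift $Z$ to an irreducible curve $Z'\subset X$, and lift $s,t$ to points of $Z'$. They lie in a common $U$. Let $x$ be a coordinate on $U$ that is nonconstant on $Z'$. Parametrize a branch of $Z'$ at $t$ by a regular arc $\gamma$ with $x(\gamma)=x(t)+u^{e_0}$. This arc has small size. The curve $C_\gamma$ is finite over $Z'\cap U$, so it contains a point $(\xi,s)$. Since $h(s)\le D^{O(1)}(h(\xi)+H)$, we have $h(\xi)\ge D^{\kappa_1-O(1)}H$.

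There are only $D^{O(1)}$ choices for $\gamma$ and $(\xi,s)$. So they are defined over a number field $L$ of small degree, and so are all elements of $R_s$ and $R_t$.

Call a set of places \emph{heavy} if its weight is at least $h(\xi)/D^{O(1)}$. A heavy set stays heavy when a set of weight $D^{O(1)}H$ is removed. So whenever we choose a small prime $\ell$, we discard the places that are not $\ell$-close.

\subsubsection*{Step 1: selection of places}
Choose a small prime $q$ as in Proposition~\ref{prop:pos}, with $G_q(\gamma)=\Sp_4(\F_q)$. Lemma~\ref{lem:mono} allows this. If both points have type $E\times\mathrm{CM}$, the class numbers of the CM fields are at most $[L:\Q]$, so their discriminants are small by Siegel's theorem. We then take $q\equiv1$ modulo both discriminants, using the quantitative form of Linnik's theorem \cite[Corollary~18.8]{IK}.

The torsor $\cT_q$ consists of all symplectic isomorphisms $A_t[q]\to A_s[q]$. By Proposition~\ref{prop:equi}, the set $\cV_0$ of $q$-close places with $\tau_v=\bar\tau$ is heavy.

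Let $\Sigma$ consist of $\infty$, $q$, and the primes $p$ with $G_p(\gamma)\ne\Sp_4(\F_p)$. Sort the places of $\cV_0$ above $\Sigma$ according to their restriction to $L$. A place $v\in\cV_0$ above a prime $p\notin\Sigma$ has a Frobenius element $\sigma_v\in\operatorname{Gal}(\Qb/\Q)$, that is, an element of its decomposition group inducing the $p$-th power map on the residue field. Sort these places according to the embedding $\sigma_v|_L$. The number of classes is small, so some class $\cV$ is heavy.

Fix primitive vectors $a_0\in V_s$ and $b_0\in V_t$. Suppose that $\cV$ lies above one place of $L$. Its members are conjugate under $\operatorname{Gal}(\Qb/L)$, which commutes with $a_0$ and $b_0$. So for any prime $\ell$, the value $\Phi_{a_0,b_0}(\tau_v)\in\F_\ell$ is independent of $v\in\cV$. By \eqref{eq:coeff}, the $\tau_v$ lie in a thin set. This contradicts \eqref{eq:thin} for a suitable small $\ell$.

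Hence there is an embedding $\sigma:L\to\Qb$ with $\sigma_v|_L=\sigma$ for all $v\in\cV$. Each $\sigma_v$ extends to an isometry of $\CC_v$. So $|\xi^\sigma|_v=|\xi|_v$, and if $v$ is $n$-close for $(\gamma,\xi,s)$ it is $n$-close for $(\gamma^\sigma,\xi^\sigma,s^\sigma)$. The isomorphism $\tau'_v$ attached to the conjugate data satisfies
\begin{equation}\label{eq:frob}
\tau_v'\,\sigma_v=\sigma_v\,\tau_v .
\end{equation}
Taking traces gives, for all $a\in R_s$ and $b\in R_t$,
\begin{equation}\label{eq:trace}
\Phi_{a^\sigma,b^\sigma}(\tau_v')=\Phi_{a,b}(\tau_v)\qquad(v\in\cV).
\end{equation}
The groups $G_\ell(\gamma^\sigma)$ and $G_\ell(\gamma)$ are isomorphic. Thus $q$ and all primes outside $\Sigma$ are good for both image curves.

\subsubsection*{Step 2: a curve through $(s,s^\sigma)$}
By \eqref{eq:coeff} and \eqref{eq:trace} for $a_0,b_0$, the pairs $(\tau_v,\tau'_v)$ lie in a thin set for every odd prime $\ell$. We have $h(\xi,\xi^\sigma)\le2h(\xi)$, and the weight of $\cV$ for $(\xi,\xi^\sigma)$ equals its weight for $\xi$. So Proposition~\ref{prop:two}, for a suitable small $\ell$, gives an irreducible polynomial $F$ of small size with $F(\xi,\xi^\sigma)=0$. It involves both variables, since $h(\xi)=h(\xi^\sigma)$ is large. For the same reason, its leading coefficient in the second variable does not vanish at $\xi$.

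By Lemma~\ref{lem:eis} and the pigeonhole principle, we can pass to a heavy subset of $\cV$ and find a branch $(e,\psi)$ of $F$ and an $e$-th root $\xi'$ of $\xi$ such that $\psi(\xi')=\xi^\sigma$ at every $v\in\cV$. Writing $\psi=cu^j(1+\sum a_iu^i)$, we may also assume $|a_i\xi'^i|_v<1$ for all $i\geq1$. Then $|\xi|_v=|c|_v|\xi'|_v^j$. If $j\le0$, this gives $\wt_\xi(\cV)\le h(c)\le D^{O(1)}H$, which is false. So $j\ge1$, and $\psi$ maps the disc $|u|\le|\xi'|_v$ into the disc $|u|\le|\xi^\sigma|_v$.

Consequently
\[
\gamma'(u)=\bigl(\gamma(u^e),\ \gamma^\sigma(\psi(u))\bigr)
\]
is a regular arc in $U^2$ of small size. The point $(\xi',s,s^\sigma)$ lies on $C_{\gamma'}$, and $h(\xi')=h(\xi)/e$. A place $v\in\cV$ that is $n$-close for $\gamma$ is $n$-close for $\gamma'$, with isomorphism $(\tau_v,\tau_v')$.

These pairs lie in a thin set, so \eqref{eq:thin} excludes case (1) of Lemma~\ref{lem:mono} for $\gamma'$. We obtain an isogeny $\phi$ with $\phi^\dagger\phi=m$. Here $m\le\exp(D^{O(1)})$, and $m$ is prime to $q$ and to all primes outside $\Sigma$. Specializing at $u=0$ and at the smooth point $(\xi',s,s^\sigma)$ gives isogenies $\phi_t:A_t\to A_t^\sigma$ and $\phi_s:A_s\to A_s^\sigma$. As $\phi$ extends over each of the discs, we have
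\begin{equation}\label{eq:phi}
\phi_s\,\tau_v=\tau'_v\,\phi_t\qquad(v\in\cV).
\end{equation}

\subsubsection*{Step 3: signs}
For $P\in\{s,t\}$ put $\theta_P(a)=\phi_P^{-1}a^\sigma\phi_P$. This automorphism of $R_P\otimes\Q$ preserves $\dagger$ and the norm, and $m\theta_P(R_P)\subset R_P$. By \eqref{eq:trace} and \eqref{eq:phi}, for every prime $\ell\nmid m$,
\[
\Phi_{\theta_s(a),\theta_t(b)}(\tau_v)=\Phi_{a,b}(\tau_v)\qquad(v\in\cV).
\]
Let $(a,b)$ be a pair of the basis vectors of Lemma~\ref{lem:mw}, from $V_s\times V_t$ or from $\fg_s\times\fg_t$. The integral tensor $m^2(\theta_s(a)\otimes\theta_t(b)-a\otimes b)$ has norm at most $\exp(D^{O(1)})$. If it were nonzero, it would be nonzero modulo all but $D^{O(1)}$ primes. By \eqref{eq:coeff}, the $\tau_v$ would lie in a thin set for a suitable small $\ell$, against \eqref{eq:thin}.

So these tensors vanish. It follows that $\theta_s$ and $\theta_t$ act on $V_s$ and $V_t$ by mutually inverse scalars. Being isometries, they act by a common sign $\epsilon_1$. Likewise they act on $\fg_s$ and $\fg_t$ by a common sign $\epsilon_2$.

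\subsubsection*{Step 4: Frobenius}
Pick one $v\in\cV$, above a prime $p$. Then $p\ne q$ and $p\nmid m$. By Lemma~\ref{lem:prol}, $\tau_v$ and $\tau'_v$ extend to the $q$-adic Tate modules, and \eqref{eq:frob} and \eqref{eq:phi} hold there. Put $\pi_P=\phi_P^{-1}\sigma_v$. Since $q\nmid m$, it is an automorphism of $T_qA_P$ and a similitude. Conjugation by $\pi_P$ induces $\theta_P$, and $\tau_v\pi_t=\pi_s\tau_v$. As $\tau_v$ lifts $\bar\tau$, Proposition~\ref{prop:pos} shows that $\pi_t$ is a scalar $\alpha\in\Z_q^\times$. Thus
\[
\sigma_v=\alpha\,\phi_t:\ T_qA_t\longrightarrow T_qA_t^\sigma .
\]

Suppose that $A_t$ has good reduction at $v$. Then $\sigma_v$ reduces to the relative Frobenius isogeny, of degree $p^2$. So $\alpha$ is induced by a quasi-endomorphism of the reduction, and its trace $4\alpha$ is rational. Comparing degrees gives $p^2=\alpha^4m^2$. This is impossible, because $p\nmid m$.

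Otherwise $A_t$ has semistable reduction with positive toric rank, because of the level structure. Take $j\geq1$ such that $\sigma_v^j$ fixes $L$. Iterating the displayed identity gives $\sigma_v^j=\alpha^j\varphi$ on $T_qA_t$, with $\varphi\in R_t$ and $\varphi^\dagger\varphi=m^j$. All eigenvalues of $\varphi$ have complex absolute value $m^{j/2}$. But the eigenvalues of $\sigma_v^j$ on the toric part and on the dual quotient differ by $p^j$ times a root of unity. This contradiction completes the proof.\qed

\subsection{Proof of Theorem~\ref{thm:height}(2)}
Lift $Z$ and $s$ as before, with $s\in U$. As $Z'$ is not complete, the abelian surface has bad semistable reduction at some point at infinity of $Z'$. Some coordinate $x$ of $U$ has a pole there. Parametrize that branch by an arc $\gamma$ of small size with $x(\gamma)=u^{-e_0}$. Since $h(s)$ is large, $x(s)\ne0$. So there is a point $(\xi,s)\in C_\gamma$, with $h(\xi)\ge D^{\kappa_1-O(1)}H$. These data are defined over a field $L$ of small degree. The local monodromy at $u=0$ is $1+N$, with $N\in\fg$, $N\neq0$ and $N^2=0$. Let $b$ generate $\fg_s$.

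Let $w$ be an infinite place of $L$ below a $1$-close place. Then $\gamma$ is holomorphic on $0<|u|<2|\xi|_w$. Let $1+N_w$ be the monodromy on $H_1(A_s,\Z)$ around the circle through $\xi$. This circle has bounded hyperbolic length. By the Schwarz lemma, $1+N_w$ moves the period point a bounded distance, so it has bounded norm for the Hodge metric. Hence the integer $c_w=\tr(bN_w)$ satisfies $|c_w|\ll\|b\|$.

Choose three distinct small primes $\ell_1,\ell_2,\ell_3$, large enough for Lemma~\ref{lem:deg}, with $G_{\ell_i}(\gamma)=\Sp_4(\F_{\ell_i})$. Require that they divide neither $N$, nor $\tr(b^2)$, nor any nonzero $c_w$. We have $b^3=\nu b$ with $\nu\mid\tr(b^2)$, so $b$ is semisimple and nonzero modulo each $\ell_i$.

Put $n=\ell_1\ell_2\ell_3$ and $\gamma'(u)=\gamma(u^n)$. The $n$-torsion of $A_{\gamma'}$ is defined over $\Qb((u))$, and we still write $N$ for the operator above. By Goursat's lemma $G_n(\gamma)=\prod_i\Sp_4(\F_{\ell_i})$. This group is perfect and $C_{\gamma'}\to C_\gamma$ is generically a cyclic cover, so $G_n(\gamma')$ is the same group. Choose a point $(\xi',s)\in C_{\gamma'}$ with $\xi'^n=\xi$. By Lemma~\ref{lem:deg} and Proposition~\ref{prop:equi}, there is a place $v$, $n$-close for $\gamma'$, such that
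\begin{equation}\label{eq:pattern}
\Phi_{b,N}(\tau_v)\ \text{ is zero modulo $\ell_1$, and nonzero modulo $\ell_2$ and modulo $\ell_3$.}
\end{equation}

Suppose that $v$ is infinite, above $w$. It is $1$-close for $\gamma$, and $\Phi_{b,N}(\tau_v)$ is a unit multiple of $c_w$ modulo $n$. The unit accounts for the choice of a generator of local monodromy. Then $\ell_1\mid c_w$, so $c_w=0$. This contradicts \eqref{eq:pattern}.

Suppose that $v$ is finite. Choose $\ell\in\{\ell_2,\ell_3\}$ with $v\nmid\ell$, and choose compatible $\ell$-power roots of $\xi'$. By Lemma~\ref{lem:prol}, evaluation at these roots gives an isomorphism $\tau:T_\ell A_{\gamma'}\to T_\ell A_s$ that agrees with $\tau_v$ modulo $\ell$. Let $\rho$ lie in the decomposition group of $v$ over $L(\xi')$. Let it act on series through their coefficients, and let it multiply $u^{1/\ell^j}$ by the same root of unity as $\xi'^{1/\ell^j}$. Then $\tau$ and $b$ commute with $\rho$. On the other hand $\rho N\rho^{-1}=\chi(\rho)N$, where $\chi$ is the $\ell$-adic cyclotomic character. Therefore
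\[
\tr(\tau^{-1}b\tau N)=\chi(\rho)\tr(\tau^{-1}b\tau N).
\]
Since $\chi(\rho)\ne1$ for some $\rho$, this trace vanishes. This contradicts \eqref{eq:pattern} again.\qed

\subsection{Applications to unlikely intersections}

\begin{prop}\label{prop:count}
Let $Z\subset\A$ be a Hodge-generic curve of degree at most $\delta$, and let $B\geq1$. The number of $s\in\Atyp(Z)$ with $[\Q(s):\Q](2+h(s))\le B$ is $O_{\delta,\epsilon}(B^\epsilon)$.
\end{prop}

\begin{proof}
Lift $s$ to a point $\Pi$ of the Siegel fundamental domain $\mathcal F$. Masser's matrix lemma (see \cite{Au}) gives $\|\operatorname{Im}\Pi\|\ll B$. So the Gram matrix of the Hodge metric and its inverse have entries $O(B)$. By Lemma~\ref{lem:mw}, a generator of $\fg_s$ is then an integer matrix of height at most $T=B^{O(1)}$.

Consider the set of pairs $(b,\Pi)$ in which $\Pi\in\mathcal F$ lies over $Z$ and $0\ne b\in\fg(\mathbb R)$ preserves the Hodge filtration of $\Pi$. As $Z$ varies with degree at most $\delta$, these sets are fibers of one family definable in $\mathbb R_{\mathrm{an},\exp}$ \cite{PS}. Apply the counting theorem of Habegger and Pila \cite[Corollary~7.2]{HP}, whose constant is uniform in the family. Either only $O_{\delta,\epsilon}(T^\epsilon)$ values of $\Pi$ occur with a rational $b$ of height at most $T$, or the set contains a continuous path along which $b$ is semialgebraic and $\Pi$ is nonconstant.

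We exclude such a path. The Lagrangian Grassmannian is the quadric of isotropic lines in $V(\CC)$. A nonzero $b\in\fg(\CC)$ has kernel of dimension at most $3$ on $V$, and its other eigenspaces are isotropic. So the Lagrangians it preserves form a variety of dimension at most one. The values of $b$ along the path lie in a complex algebraic curve. Hence the values of $\Pi$ lie in an algebraic subvariety of dimension at most two. There are uncountably many of them, so this subvariety contains a component $\widetilde Z$. But the Zariski closure of $\widetilde Z$ is stable under the Zariski dense group $\Gamma_Z$, so it is the whole three-dimensional quadric.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zp}]
Let $K$ be the field of definition and write $H=H_Z$. Implied constants now depend on $\delta$ and $\epsilon$, and $\epsilon$ denotes an arbitrarily small positive number.

If $Z$ is complete, choose $s_0\in\Atyp(Z)$ of height within $1$ of the infimum, and put $d_0=[K(s_0):K]$. Its $d_0$ conjugates lie in $\Atyp(Z)$. Proposition~\ref{prop:count} gives $d_0\ll(kd_0H)^\epsilon$, so $d_0\ll(kH)^\epsilon$. If $Z$ is not complete, put $d_0=1$.

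Let $s\in\Atyp(Z)$ and $d_s=[K(s):K]$. By Theorem~\ref{thm:height},
\[
h(s)\ll(kd_0d_s\log H)^\kappa H .
\]
Applying Proposition~\ref{prop:count} to the conjugates of $s$ gives $d_s\ll(kd_sH)^\epsilon$, so $d_s\ll(kH)^\epsilon$. The height bound follows. Every $s\in\Atyp(Z)$ now satisfies $[\Q(s):\Q](2+h(s))\ll(kH)^{O(1)}$, and a last application of Proposition~\ref{prop:count} bounds $|\Atyp(Z)|$. In particular the infimum above is attained.
\end{proof}

\begin{remark}\label{rem:sharp}
For large integers $n$, the Jacobian $s_n$ of $y^2=x^5+x^3+nx$ has type $E^2$, and $h(s_n)\to\infty$. Fix one of these points as $s_0$, and fix a genus two Jacobian over $\Qb$ with endomorphism ring $\Z$. Interpolate the Rosenhain coordinates of these two points and of $s_n$ by a quadratic map $\mathbb A^1\to\mathbb A^3$. The resulting curves $Z_n\subset\A$ are Hodge generic, have bounded degree, and are defined over fields of bounded degree. They satisfy $H_{Z_n}\ll h(s_n)$. So no exponent of $H$ below $1$ is possible in Theorem~\ref{thm:height}(1) or in the height bound of Theorem~\ref{thm:zp}.
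\end{remark}

\begin{thebibliography}{99}
\bibitem{An89} Y. Andr\'e, \emph{$G$-functions and geometry}, Vieweg, 1989.
\bibitem{An92} Y. Andr\'e, Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part, \emph{Compositio Math.} 82 (1992).
\bibitem{Au} P. Autissier, Un lemme matriciel effectif pour les vari\'et\'es ab\'eliennes principalement polaris\'ees, \emph{Forum Math.} 25 (2013).
\bibitem{BB} Yu. Bilu and A. Borichev, Remarks on Eisenstein's theorem, \emph{J. Aust. Math. Soc.} 94 (2013).
\bibitem{Bo} E. Bombieri, On Weil's ``th\'eor\`eme de d\'ecomposition'', \emph{Amer. J. Math.} 105 (1983).
\bibitem{BGS} J.-B. Bost, H. Gillet and C. Soul\'e, Heights of projective varieties and positive Green forms, \emph{J. Amer. Math. Soc.} 7 (1994).
\bibitem{DO1} C. Daw and M. Orr, Unlikely intersections with $E\times\mathrm{CM}$ curves in $\mathcal A_2$, \emph{Ann. Sc. Norm. Super. Pisa} 22 (2021).
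\bibitem{DO2} C. Daw and M. Orr, Quantitative reduction theory and unlikely intersections, \emph{Int. Math. Res. Not.} (2022).
\bibitem{DO3} C. Daw and M. Orr, The large Galois orbits conjecture under multiplicative degeneration, arXiv:2306.13463.
\bibitem{De} P. D\`ebes, $G$-fonctions et th\'eor\`eme d'irr\'eductibilit\'e de Hilbert, \emph{Acta Arith.} 47 (1986).
\bibitem{Del} P. Deligne, Th\'eorie de Hodge II, \emph{Publ. Math. IH\'ES} 40 (1971).
\bibitem{GR} \'E. Gaudron and G. R\'emond, Polarisations et isog\'enies, \emph{Duke Math. J.} 163 (2014).
\bibitem{HP} P. Habegger and J. Pila, O-minimality and certain atypical intersections, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 49 (2016).
\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.
\bibitem{KPS} T. Krick, L. M. Pardo and M. Sombra, Sharp estimates for the arithmetic Nullstellensatz, \emph{Duke Math. J.} 109 (2001).
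\bibitem{MW} D. Masser and G. W\"ustholz, Endomorphism estimates for abelian varieties, \emph{Math. Z.} 215 (1994).
\bibitem{No} M. V. Nori, On subgroups of $\mathrm{GL}_n(\mathbb F_p)$, \emph{Invent. Math.} 88 (1987).
\bibitem{OAI} OpenAI, \emph{The $E\times\mathrm{CM}$ component of Zilber--Pink for curves in $\mathcal A_2$}; \emph{Elliptic squares and Zilber--Pink for curves in $\mathcal A_2$}; and their quaternionic companion. Preprints, September 2026, result 016 at github.com/openai/math.
\bibitem{Pa1} G. Papas, On the $v$-adic values of $G$-functions, arXiv:2510.11806.
\bibitem{Pa2} G. Papas, $G$-functions and quaternionic multiplication in $\mathcal A_2$, arXiv:2510.19683.
\bibitem{Pa3} G. Papas, The Zilber--Pink conjecture for curves in $Y(1)^3$, arXiv:2611.39180.
\bibitem{Paz} F. Pazuki, Theta height and Faltings height, \emph{Bull. Soc. Math. France} 140 (2012).
\bibitem{PS} Y. Peterzil and S. Starchenko, Definability of restricted theta functions and families of abelian varieties, \emph{Duke Math. J.} 162 (2013).
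\bibitem{PZ} J. Pila and U. Zannier, Rational points in periodic analytic sets and the Manin--Mumford conjecture, \emph{Rend. Lincei Mat. Appl.} 19 (2008).
\bibitem{Si} A. Silverberg, Fields of definition for homomorphisms of abelian varieties, \emph{J. Pure Appl. Algebra} 77 (1992).
\bibitem{Sp} V. G. Sprind\v{z}uk, Arithmetic specializations in polynomials, \emph{J. Reine Angew. Math.} 340 (1983).
\end{thebibliography}

\end{document}
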